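\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example}{Example}
\theoremstyle{remark}
\newtheorem*{notation}{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Hess}{\mathrm{Hess}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tS}{\tilde\Sigma}

\title{The ends of manifolds with faster than quadratic curvature decay}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

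A complete noncompact Riemannian manifold is called asymptotically flat if its curvature decays faster than quadratically. Such manifolds occur as gravitational instantons and as bubbles of degenerating Einstein metrics, and most of the analysis on them starts from a model metric at infinity.

Throughout the paper, $(M^n,g)$ is connected, complete and noncompact, $n\ge2$, and
\begin{equation}\label{AF}
|\Rm|\le \frac{K(r)}{r^2}\quad\text{for } r\ge1,\qquad \int_1^\infty\frac{K(s)}{s}\,ds<\infty .
\end{equation}
Here $r$ is the distance to a point $o$, and $K$ is positive and nonincreasing. After enlarging $K$ (see Section 2), we assume that $s^aK(s)$ is nondecreasing for some $a\in(0,1)$. We put
$$\eta(t)=\int_t^\infty \frac{K(s)}{s}\,ds.$$
The basic case is $|\Rm|=O(r^{-2-\epsilon})$ with $0<\epsilon<1$, where $\eta(t)=Ct^{-\epsilon}$. There are two natural questions.
\begin{enumerate}
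\item Does \eqref{AF} alone force every end of $M$ to be asymptotic to an explicit model metric?
\item Which volume growth rates, tangent cones and topological types can such an end have?
\end{enumerate}

These questions go back to the 1980s. Abresch \cite{Abresch} proved that there are finitely many ends, and Kasue \cite{Kasue} studied the tangent cone at infinity. Eschenburg and Schroeder \cite{ES} classified the ends which are exactly flat. Bando, Kasue and Nakajima \cite{BKN} answered the first question for ends of maximal volume growth: they are ALE. Greene, Petersen and Zhu \cite{GPZ} and Petrunin and Tuschmann \cite{PT} studied the cones of simply connected ends, and Li and Sun \cite{LS1} settled the case left open in \cite{PT}.

For collapsed ends, the known answers to the first question require more hypotheses. Minerbe \cite{Minerbe} and Niikura \cite{Niikura} constructed circle and torus fibrations under assumptions on volume and holonomy. G.~Chen and X.~Chen \cite{CC} proved that a hyperk\"ahler 4-manifold with $|\Rm|=O(r^{-2-\epsilon})$ is ALE, ALF, ALG or ALH. The most general result in arbitrary dimension that we know of is due to X.~Chen and Y.~Li \cite{CL}. They assume \eqref{AF}, and that the holonomy of all geodesic loops shorter than a fixed multiple of $r$ tends to the identity. They conclude that the end is a torus fibration over an ALE end. For Ricci-flat 4-manifolds, quadratic decay is already enough for a classification. Sun and Zhang \cite{SZ} treated the hyperk\"ahler case. M.~Li and Zhang \cite{LZ} have classified the tangent cones in general, and they announce asymptotic models in a companion paper.

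The holonomy hypothesis excludes some very simple spaces. One is the quotient of $\R^4$ by a screw motion with irrational angle, which is the model of the generic Riemannian Kerr metric and of instantons in \cite{LS2}. Another is the quotient of Taub-NUT$\,\times\,\R$ by a translation composed with an irrational rotation of the base $\R^3$. Both have cubic volume growth, but their tangent cone is a half-plane. Our first theorem says that spaces of these two kinds describe all ends.

\begin{theorem}\label{main1}
(Main Theorem 1) Let $(M^n,g)$ satisfy \eqref{AF}. Then every end of $M$ is asymptotic at rate $\eta$ to a standard end, which is either flat or a quotient of the end of Taub-NUT$\,\times\,\R^{n-4}$. If $g$ is Ricci-flat, the asymptotics hold with all derivatives.
\end{theorem}

The standard ends are listed in Section 2. There is no hypothesis on the dimension, the volume, the holonomy, the topology or the Ricci curvature. Every standard end occurs, as one sees by doubling it. The integral condition in \eqref{AF} cannot be relaxed: if the integral diverges, every noncompact surface has a complete metric with that curvature bound \cite[Theorem C]{Abresch}. There are even hyperk\"ahler metrics with $|\Rm|=O(r^{-2}/\log r)$ whose cross-section is a Heisenberg nilmanifold up to a finite cover \cite{Hein}.

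The second question can now be answered.

\begin{theorem}\label{main2}
(Main Theorem 2) Let $E$ be an end of a manifold satisfying \eqref{AF}. There are an integer $1\le l\le n$ and a constant $c>0$ with the following properties.
\begin{enumerate}
\item $\mathrm{Vol}(E\cap B(o,t))=c\,t^l\,(1+O(\eta(t)))$.
\item The tangent cone of $E$ is a ray if $l=1$. It is a ray, a flat sector or a flat 2-dimensional cone if $l=2$. If $l\ge3$ it is $\R^l/H$, where $H\subset\mathrm{O}(l)$ is compact and has abelian identity component.
\item $\pi_1(E)$ is virtually abelian. The cross-section of $E$ is finitely covered by $\mathbb{T}^{n-1}$ (for $l\le2$), by an $\Sp^{l-1}$-bundle over $\mathbb{T}^{n-l}$ (for $l\ge3$), or by an $\Sp^3$-bundle over $\mathbb{T}^{n-4}$ (for $l=3$).
\end{enumerate}
\end{theorem}

Our main tool is the idea of \cite[Sections 3.2 and 3.4]{CC}. When a geodesic loop is slid towards infinity, its length and its holonomy satisfy a pair of differential inequalities, and ODE comparison makes both converge. In \cite{CC}, special properties of $\mathrm{SU}(2)$ are used to control the holonomy of short loops. We slide a whole cross-section instead, and we keep whatever holonomy appears in the limit. This gives an exactly flat connection, and with it a Gauss map from the universal cover of the cross-section onto a sphere. The fibers of this map replace the torus fibers of the earlier works. Their images in the cross-section need not be closed. They are simply connected unless the sphere is $\Sp^2$, and this exception produces Taub-NUT.

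Some other ingredients have precedents. Corollary \ref{rays} is due to Abresch and Kasue. For simply connected ends, the local geometry in Theorem \ref{radial} was found by another method in \cite{PT}. Developing a foliation onto a homogeneous space is classical \cite{Blumenthal}, and the last smoothing step is Karcher's \cite{Karcher}.

\section{Notations and definitions}

Let $Y_1$ be a point, let $Y_2=\R$ be the universal cover of the unit circle, and let $Y_l=\Sp^{l-1}$ for $l\ge3$.

\begin{example}
A \emph{standard end} is a manifold $(T,\infty)\times\tS/\Gamma$ with a metric $h$ of one of the following types. In both types, $\Gamma$ acts freely, properly discontinuously and cocompactly on $\tS$.
\begin{enumerate}
\item (Flat type) $\tS=Y_l\times\R^{n-l}$, $\Gamma\subset\Isom(Y_l)\times\Isom(\R^{n-l})$, and
$$h=dt^2+t^2g_{Y_l}+|dy|^2.$$
\item (Taub-NUT type, $l=3$) $\tS=\Sp^3\times\R^{n-4}$. Let $m>0$, and let $\omega_0$ be the standard connection form of the Hopf fibration, scaled so that $d\omega_0$ is $2m$ times the area form of the unit sphere. The group $\Gamma\subset \mathrm{O}(4)\times\Isom(\R^{n-4})$ preserves $g_{\Sp^2}$ and $\omega_0^2$, and
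$$h=\Big(1+\frac{2m}t\Big)(dt^2+t^2g_{\Sp^2})+\Big(1+\frac{2m}t\Big)^{-1}\omega_0^2+|dy|^2.$$
\end{enumerate}
The image of $\Gamma$ in $\Isom(Y_l)$ is not required to be discrete.
\end{example}

\begin{definition}
An end of $M$ is \emph{asymptotic at rate $\eta$} to a standard end if, for some $T$, there is a diffeomorphism $F$ from $(T,\infty)\times\tS/\Gamma$ onto a neighborhood of infinity in the end such that
$$|(\nabla^h)^j(F^*g-h)|_h=O(t^{-j}\eta(t)),\qquad j=0,1.$$
The asymptotics hold \emph{with all derivatives} if this is true for every $j\ge0$.
\end{definition}

To obtain the normalization of $K$, replace $K(t)$ by $\sup_{1\le s\le t}(s/t)^{1/2}K(s)$. This function is nonincreasing and at most $t^{-1/2}(K(1)+\int_1^tK(s)s^{-1/2}ds)$, so it satisfies \eqref{AF} by Fubini's theorem. With the normalization, $t^a\eta(t)$ is nondecreasing, and
\begin{equation}\label{eta}
K(t)+\frac1t=O(\eta(t)),\qquad \int_1^t\eta+\sum_{1\le 2^j\le t}2^j\eta(2^j)=O(t\eta(t)).
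\end{equation}

\begin{notation}
We put $k(t)=\sup_{\{r\ge t/2\}}|\Rm|$ and $I(R)=\int_R^\infty t\,k(t)\,dt$. Then $k(t)\le CK(t)/t^2$ and $I(t)\le C\eta(t)$ for $t\ge1$, and $I(0)<\infty$. The symbol $o(1)$ denotes a quantity that tends to $0$ uniformly as the radius under discussion tends to infinity. A tilde denotes the universal cover. Equivariant functions and forms with values in a representation of the fundamental group are identified with sections of the corresponding flat bundle. $P_W$ is the orthogonal projection onto a subspace $W$. We fix a smooth function $\chi\ge0$ with $\chi=1$ near $0$ and $\chi=0$ on $[1,\infty)$.
\end{notation}

\section{The Gauss map at infinity}

The goal of this section is Theorem \ref{foliation}, which foliates an end by geodesics with prescribed directions at infinity. The first subsection contains the sliding estimate. The second determines the distance function in local covering spaces and produces the integer $l$. The third constructs the limiting holonomy, and the fourth constructs the foliation.

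\subsection{Sliding along geodesics}

Let $\sigma$ be a ray from $o$, and let $c_s(t)$, for $s\in[0,1]$ and $t\ge R\ge0$, be a family of unit speed geodesics with $c_0=\sigma$. Put
$$J=\partial_sc_s,\qquad L(t)=\int_0^1|J|\,ds,\qquad H(t)=\int_0^1|J'|\,ds.$$
These play the roles of the length and the holonomy in \cite{CC}.

\begin{lemma}\label{sliding}
If $L(R)\le\delta R$, $H(R)\le\delta$ and $\delta e^{I(R)}<1/2$, then $L(t)\le\delta e^{I(R)}t$ for all $t\ge R$.
\end{lemma}

\begin{proof}
As long as $L(t)\le t/2$, the curve $s\mapsto c_s(t)$ lies in $\{r\ge t/2\}$. So $L'\le H$ and $H'\le kL$ by the Jacobi equation. Let $f(t)=\delta+\int_R^tkL$. Then $H\le f$ and $L\le tf$, so $f'\le tkf$ and $f\le\delta e^{I(R)}$. Therefore $L(t)$ never reaches $t/2$ for $t>0$.
\end{proof}

\begin{corollary}\label{rays}
Every point $x$ is within distance $o(r(x))$ of a ray from $o$. For each $\delta>0$, the annulus $\{t/4\le r\le4t\}$ is covered by a bounded number of balls of radius $\delta t$ as $t\to\infty$.
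\end{corollary}

\begin{proof}
If $x_i\to\infty$, the minimal geodesics from $o$ to $x_i$ subconverge to a ray $\sigma$. Lemma \ref{sliding} with $R=0$ gives $d(x_i,\sigma(r(x_i)))=o(r(x_i))$. For the second statement, apply the same lemma to a finite net in the set of initial directions of rays.
\end{proof}

\subsection{The distance function in local covering spaces}

For large $r(x)$, the map $\exp_x$ is a local diffeomorphism on the ball of radius $r(x)/2$. Harmonic coordinates for the pulled back metric \cite{JK} give a local diffeomorphism
$$\psi_x:B=B(0,1/10)\subset\R^n\to M,\qquad\psi_x(0)=x,$$
such that $r(x)^{-2}\psi_x^*g$ is Euclidean up to an error $O(K(r(x)))$ in $C^1$. By Hessian comparison, the squared distance of the rescaled metric on the local cover is $|p-p'|^2+O(K)$ in $C^2$, as a function of $p$. If $g$ is Ricci-flat, both estimates hold in every $C^j$ by elliptic regularity. We fix one such \emph{chart} for each $x$.

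The following counting argument is standard; compare \cite{CGT}.

\begin{lemma}\label{mean}
Suppose that the sectional curvature of a complete manifold is bounded in absolute value by $(10\delta)^{-2}$ on $B(x,3\delta)$. For $f\ge0$, the mean of $f\circ\exp_x$ over the ball of radius $\delta$ is at most a dimensional constant times the mean of $f$ over $B(x,\delta)$.
\end{lemma}

\begin{proof}
Let $N$ be the number of preimages of $x$ in the ball of radius $2\delta$. By lifting a minimal geodesic to $x$, we see that each point of $B(x,\delta)$ has at most $N$ preimages in the ball of radius $\delta$, and at least $N$ in the ball of radius $3\delta$. The first fact bounds the integral upstairs by $N\int_{B(x,\delta)}f$. The second gives $N\,\mathrm{Vol}\,B(x,\delta)\le C\delta^{\dim}$.
\end{proof}

\begin{theorem}\label{radial}
There is a smooth function $u$ outside a compact set with $u/r\to1$ and $|\nabla u|\to1$. Hence $M$ has finitely many ends, and each is a component $E\cong\Sigma\times[R_0,\infty)$ of $\{u\ge R_0\}$, with $\Sigma$ closed and connected. On each end the following hold.
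\begin{enumerate}
\item The level set $\Sigma_t=E\cap\{u=t\}$ has intrinsic diameter $O(t)$.
\item The rays from $o$ satisfy $\sigma'=\nabla u+o(1)$.
\item There are an integer $1\le l\le n$ and a continuous field $P$ of orthogonal projections of rank $l$ with
$$\Hess(u^2/2)=P+o(1),\qquad P\nabla u=\nabla u+o(1).$$
\item Parallel transport along a path of length $O(t)$ in $\{r\ge t/2\}$ preserves $P$ up to $o(1)$.
\end{enumerate}
\end{theorem}

\begin{proof}
{\bf Step 1.} Let $\cL$ be the set of uniform limits $\rho$ of the functions $r_x=r\circ\psi_x/r(x)$ along sequences $x_i\to\infty$. We claim that each $\rho\in\cL$ is $C^{1,1}$, with
\begin{equation}\label{rho}
|\nabla\rho|=1,\qquad 0\le\rho\,\Hess\rho\le \mathrm{Id}-d\rho\otimes d\rho.
\end{equation}
Write $R=r(x_i)$, and fix a small $\tau>0$. Apply Hessian comparison to the parts of the minimal geodesics from $o$ that lie in $\{r\ge\tau R\}$. This gives $\Hess(r-\tau R)^2\le(2+o(1))g$ on $\psi_{x_i}(B)$, in the barrier sense. Letting $i\to\infty$ and then $\tau\to0$, we see that $\rho^2-|p|^2$ is concave.

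Next fix $p_0\in B$ and a large $\Lambda$. Choose a ray passing within $o(R)$ of $\psi_{x_i}(p_0)$, and let $y_i$ be its point with $r=\Lambda R$. Then $r\ge\Lambda R-d(\cdot,y_i)$, with equality up to $o(R)$ at $\psi_{x_i}(p_0)$. If $w$ lies on a minimal geodesic from $z\in\psi_{x_i}(B)$ to $y_i$, then
$$2r(w)\ge r(z)+r(y_i)-d(z,y_i)\ge R.$$
So Hessian comparison applies to $d(\cdot,y_i)$. In the limit, $\rho+|p|^2/(2\Lambda-4)$ has a convex minorant on $B$ that touches it at $p_0$. Since $p_0$ and $\Lambda$ are arbitrary, $\rho$ is convex. Finally, $\rho$ is 1-Lipschitz and has slope 1 along limits of minimal geodesics from $o$. This proves \eqref{rho}, and shows that those limits are gradient lines of $\rho$.

{\bf Step 2.} For $r(x)$ comparable to $2^j$, let $u_j(x)$ be the mean of $r\circ\exp_x$ with respect to the pulled back volume and the weight $\chi(|v|^2/(\delta2^j)^2)$. In a chart this is integration against a smooth function of the squared distance, so $u_j$ is smooth. Let $\rho\in\cL$ be nearest to $r_x$ in the uniform norm; their distance is $o(1)$. For fixed small $\delta$, the function $u_j\circ\psi_x/r(x)$ differs from the Euclidean mollification of $\rho$ by $o(1)$ in $C^2$, away from $\partial B$. This remains true for $\delta=\delta_j$ if $\delta_j\to0$ slowly enough.

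Glue the $u_j$ by a dyadic partition of unity made of cut-offs of the functions $u_j/2^j$. This partition is bounded in $C^2$ in the charts. Call the result $u$. Since all the $u_j$ are $C^1$-close to the same $\rho$, we have, locally in $B$:
\begin{itemize}
\item[$(*)$] $u\circ\psi_x/r(x)$ is $o(1)$-close to $\rho$ in $C^1$, and its Hessian is $o(1)$-close to an average of $\Hess\rho$ over a ball of radius $o(1)$.
\end{itemize}
This gives $u/r\to1$, $|\nabla u|\to1$, statement 2, and
\begin{equation}\label{hessu}
-o(1)g\le u\,\Hess\,u\le(1+o(1))g-du\otimes du.
\end{equation}
A curve of length at most $t/10$ with endpoints on $\Sigma_t$ can be pushed into $\Sigma_t$ along the gradient lines, and by \eqref{hessu} its length grows by a bounded factor. So statement 1 follows from Corollary \ref{rays} and the connectedness of $\Sigma_t$.

{\bf Step 3.} Write the principal curvatures of $\Sigma_t$ as $\kappa_1/t,\dots,\kappa_{n-1}/t$, and put $\kappa=\sum\kappa_b$. By \eqref{hessu}, $-o(1)\le\kappa_b\le1+o(1)$. Let brackets denote the mean over $\Sigma_t$, and put $N(t)=\langle\kappa\rangle$. The level sets move with normal speed $f=1/|\nabla u|$ in the direction $\mathbf n=\nabla u/|\nabla u|$. In the variation of the mean curvature, the term $\Delta_{\Sigma_t}f$ integrates to zero. Hence
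$$\frac{d}{dt}|\Sigma_t|=\int_{\Sigma_t}\frac{f\kappa}t,\qquad
\frac{d}{dt}\int_{\Sigma_t}\frac\kappa t=\int_{\Sigma_t}f\Big(\frac{\kappa^2-\sum\kappa_b^2}{t^2}-\mathrm{Ric}(\mathbf n,\mathbf n)\Big).$$
It follows that
$$tN'=G+o(1),\qquad G=\big\langle(\kappa-N)^2\big\rangle+\Big\langle\sum_b|\kappa_b(1-\kappa_b)|\Big\rangle.$$
Since $\mathrm{dist}(\kappa,\mathbb Z)\le2\sum|\kappa_b(1-\kappa_b)|$ and $G$ is bounded, we have $\mathrm{dist}(N,\mathbb Z)^2\le CG$. So for large $t$, the bounded function $N$ crosses any given non-integer only upwards. Therefore it converges. The limit is an integer $l-1\in[0,n-1]$, because otherwise $tN'$ would have a positive lower bound. We conclude that $\int_{R/2}^{2R}G\,dt/t\to0$.

By \eqref{hessu}, $\Delta(u^2/2)=1+\kappa+o(1)$. So the mean of $|\Delta(u^2/2)-l|^2$ over $E\cap\{R/2\le u\le2R\}$ tends to $0$.

{\bf Step 4.} By statement 1 and volume comparison along chains of balls, $B(x,r(x)/9)$ has a definite fraction of the volume of this annulus when $x\in E$ and $R=r(x)$. Let $\rho$ be a limit along a sequence in $E$, and put $w=\rho^2/2$. Lemma \ref{mean} shows that $\Delta w=l$ weakly, so $w$ is smooth. Taking the Laplacian of $|\nabla w|^2=2w$ gives $|\Hess\,w|^2=l$. The entries of $\Hess\,w$ are harmonic, so a second Laplacian shows that $\Hess\,w$ is a constant matrix $P_0$. Now $|\nabla w|^2=2w$ forces $P_0^2=P_0$ and $\rho(p)=|P_0(p+b)|$ for a unit vector $b=P_0b$. The rank of $P_0$ is $l$.

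This applies to every end, so $\cL$ is bounded in $C^3$, and the closeness in $(*)$ holds in $C^2$. Let $P$ be the spectral projection of $\Hess(u^2/2)$ for the eigenvalues near 1. In each chart it is constant up to $o(1)$. This proves statement 3. Statement 4 follows by cutting the path into a bounded number of pieces, each of which lifts to a chart.
\end{proof}

\subsection{The holonomy at infinity}

Fix an end $E$ with $R_0$ large, and let $\Gamma=\pi_1(E)$. Let $\cU$ be the set of pairs $z=(x,v)$, where $x\in E$ and $v$ is a unit vector making an angle less than $1/10$ with $\nabla u(x)$. Then $\pi_1(\cU)=\Gamma$. Let $\cU_R$ be the part of $\cU$ over $\Sigma_R$. Let $c_z(t)$, $t\ge u(x)$, be the geodesic that starts at time $u(x)$ from $x$ with velocity $v$. For $\zeta\in T_z\cU$, let $J_\zeta(t)$ be the derivative of $z\mapsto c_z(t)$. It is a Jacobi field.

\begin{lemma}\label{escape}
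If $R_0$ is large, then $|r(c_z(t))-t|\le t/4$. Moreover, with $R=u(x)$ and $\|\zeta\|=|J_\zeta(R)|/R+|J_\zeta'(R)|$,
$$|J_\zeta(t)|\le2t\|\zeta\|,\qquad\int_t^\infty k\,|J_\zeta|\le C\eta(t)\|\zeta\|.$$
\end{lemma}

\begin{proof}
By Corollary \ref{rays}, there is a ray with $d(\sigma(R),x)=o(R)$. By Theorem \ref{radial}, we can join $\sigma'(R)$ to $v$ by a path of unit vectors with $L(R)=o(R)$ and $H(R)\le1/10+o(1)$. Lemma \ref{sliding} with $\delta=1/5$ gives the first statement. So $|J_\zeta''|\le k|J_\zeta|$, and the proof of that lemma gives the rest.
\end{proof}

Parallel transport along $c_z$ identifies $T_{c_z(t)}M$ with $T_xM$. Pulling back the Levi-Civita connection by $z\mapsto c_z(t)$, we obtain a metric connection $\nabla^t$ on the bundle with fiber $T_xM$ over $\cU\cap\{u\le t\}$. Its derivative $\partial_t\nabla^t_\zeta$ is the curvature endomorphism of the pair $(c_z',J_\zeta)$. By Lemma \ref{escape}, $\nabla^t$ converges locally uniformly to a continuous metric connection $D$, and
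\begin{equation}\label{D}
|D_\zeta-\nabla^t_\zeta|\le\int_t^\infty k\,|J_\zeta|.
\end{equation}
The curvature of $\nabla^t$ is $O(t^2k(t))$ on compact sets, and this tends to $0$. Hence $D$ has trivial holonomy on contractible loops. A parallel frame on $\tilde\cU$ therefore gives a representation
$$A:\Gamma\to\mathrm{O}(n)$$
and an equivariant $C^1$ family of isometries $\theta_z:T_xM\to\R^n$, in which $D$ is the ordinary derivative. We extend $\theta_z$ along $c_z$ by parallel transport.

The \emph{direction at infinity} of $c_z$ is $\Theta(z)=\theta_z(v)$. Since $\nabla_\zeta^tv=J_\zeta'(t)$,
\begin{equation}\label{dTheta}
d\Theta(\zeta)=\lim_{t\to\infty}\theta_zJ_\zeta'(t)=\theta_zJ_\zeta'(R)+O(\eta(R))\|\zeta\|.
\end{equation}

\begin{proposition}\label{W}
Put $P_t(z)=\theta_zP(c_z(t))\theta_z^{-1}$. There are a $\Gamma$-invariant subspace $W\subset\R^n$ of dimension $l$ and sequences $t_i,R_i\to\infty$ such that
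\begin{enumerate}
\item $P_{t_i}\to P_W$ locally uniformly on $\tilde\cU$;
\item $\theta_zP(x)\theta_z^{-1}=P_W+o(1)$ for all $z\in\tilde\cU$ over $\Sigma_{R_i}$.
\end{enumerate}
\end{proposition}

\begin{proof}
A fixed path in $\tilde\cU$ slides to a path of length $O(t)$ in $\{r\ge t/2\}$. By Theorem \ref{radial} and \eqref{D}, the oscillation of $P_t$ on any compact set tends to $0$. So some sequence $P_{t_i}$ converges to a constant projection $P_W$. Each $P_t$ is equivariant, so $W$ is invariant.

Let $\sigma$ be a ray from $o$ into $E$. For $s\ge s_0$, the curve $z(s)=(\sigma(s),\sigma'(s))$ lies in $\cU$; lift it to $\tilde\cU$. All the geodesics $c_{z(s)}$ are parts of $\sigma$, so $\theta_{z(s)}$ is parallel along $\sigma$ in the usual sense. Hence statement 1 at $z(s_0)$ gives statement 2 at one point over $\Sigma_{R_i}$, where $R_i=u(c_{z(s_0)}(t_i))$. The set $\cU_R$ has bounded diameter for the norm $\|\cdot\|$. On it, \eqref{D} with $t=R$ says that $D$ differs from the Levi-Civita connection by $O(\eta(R))\|\cdot\|$. So Theorem \ref{radial} and the invariance of $W$ give statement 2 everywhere.
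\end{proof}

\subsection{Foliating the end by geodesics}

Let $V=W^\perp$, and let $\Sp(W)$ be the unit sphere of $W$.

\begin{theorem}\label{foliation}
For some $R$ and $\Sigma=\Sigma_R$, there are a smooth equivariant submersion $\nu:\tS\to\Sp(W)$, a $C^1$ diffeomorphism $\Phi:\Sigma\times[R,\infty)\to E\cap\{u\ge R\}$, and equivariant $\R^n$-valued 1-forms $\alpha_t$ on $\tS$ with the following properties. Put $\cF=\ker d\nu$, and let $|\cdot|_t$ be the norm of the metric $t^2|d\nu|^2+g|_\Sigma$.
\begin{enumerate}
\item $\Phi^*g=|d(t\nu)+\alpha_t|^2$, and this metric is uniformly equivalent to $dt^2+|\cdot|_t^2$.
\item $\alpha_t$, $\partial_t\alpha_t$ and the weak differential $d\alpha_t$ on $\tS$ are continuous, and
$$|\alpha_t|_t\le C,\qquad|\partial_t\alpha_t|_t+|d\alpha_t|_t\le C\eta(t)/t.$$
\item On $\cF$ we have $\alpha_t=\beta+O(\eta(t))$, where $\beta$ is continuous, closed on each leaf, and independent of $t$. The map $P_V\beta:\cF\to V$ is an isomorphism at each point.
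\item $P_W\beta$ is a uniform limit of forms $df_i|_\cF$, where the $f_i:\tS\to W$ are equivariant $C^1$ functions.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $R=R_i$ large. Until $R$ is fixed, $o(1)$ refers to $i\to\infty$. Put $\Theta_0(x)=\Theta(x,\mathbf n(x))$ on $\tS$. For $\xi$ tangent to $\Sigma$ we have $R\nabla_\xi\mathbf n=P\xi+o(|\xi|)$. By \eqref{dTheta} and Proposition \ref{W}, $\Theta_0$ is $o(1)$-close to $W$ and $R\,d\Theta_0=P_W\theta+o(1)$. Let $\nu$ be a smooth equivariant map to $\Sp(W)$ that is sufficiently $C^1$-close to $P_W\Theta_0/|P_W\Theta_0|$. Then
\begin{equation}\label{dnu}
\nu=\Theta_0+o(1),\qquad R\,d\nu(\xi)=P_W\theta\xi+o(|\xi|).
\end{equation}
The space $\theta(T\Sigma)=\Theta_0^\perp$ is close to $(W\cap\nu^\perp)\oplus V$. So $\nu$ is a submersion, and $\cF$ has rank $n-l=\dim V$.

By \eqref{D} and \eqref{dTheta}, the map $v\mapsto\Theta(x,v)$ is $o(1)$-close in $C^1$ to the linear isometry $\theta_{(x,\mathbf n)}$. Hence there is a unique $v(x)=\mathbf n(x)+o(1)$ with $\Theta(x,v(x))=\nu(x)$. It is $C^1$ and descends to $\Sigma$. Define $\Phi(x,t)=c_{(x,v(x))}(t)$. From now on $\theta$ means $\theta_{(x,v(x))}$; this does not affect \eqref{dnu}.

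For $\xi\in T_x\tS$, put $J(t)=\theta\,d\Phi(\xi)\in\R^n$. Then $J''=-\mathcal RJ$ with $|\mathcal R|\le k$, and $J'(\infty)=d\nu(\xi)$ by \eqref{dTheta}. So
\begin{equation}\label{integral}
J(t)=\theta\xi+(t-R)\,d\nu(\xi)+\int_R^\infty(\min\{t,\tau\}-R)\,\mathcal R(\tau)J(\tau)\,d\tau.
\end{equation}
For the supremum norm with any weight $b_0+b_1t$, where $b_0>0$ and $b_1\ge0$, the integral operator has norm at most $I(R)=o(1)$. Thus \eqref{integral} has only one solution of linear growth, and it is given by the Neumann series. Using the weight $|\xi|+t|d\nu(\xi)|$ and \eqref{dnu}, we find
\begin{equation}\label{J}
J(t)=P_V\theta\xi+t\,d\nu(\xi)+o(1)\big(|\xi|+t|d\nu(\xi)|\big).
\end{equation}
The two main terms are orthogonal to each other and to $\theta(\partial_t\Phi)=\nu$. Also $|\xi|\le2|P_V\theta\xi|+2R|d\nu(\xi)|$ by \eqref{dnu}. So $\Phi$ is a local diffeomorphism, and statement 1 holds with
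$$\alpha_t(\xi)=J(t)-t\,d\nu(\xi).$$

By Lemma \ref{escape}, $\Phi$ is proper and $u\circ\Phi>R$ for $t\ge2R$. For $R\le t\le2R$, the function $u\circ\Phi$ increases in $t$, by \eqref{hessu}. So $\Phi$ is a covering of $E\cap\{u\ge R\}$ with one sheet over $\Sigma$. It is therefore a diffeomorphism. We now fix $R$.

For $\tau\ge t$ we have $|J(\tau)|\le C(\tau/t)|\xi|_t$. Hence
\begin{equation}\label{tail}
\int_t^\infty k|J|\le C\frac{\eta(t)}t|\xi|_t.
\end{equation}
This bounds $\partial_t\alpha_t(\xi)=J'(t)-J'(\infty)$. Since the Levi-Civita connection is torsion free, the differential of the $C^1$ form $\zeta\mapsto\theta J_\zeta(t)$ on $\tilde\cU$ is its wedge product with $D-\nabla^t$. Pull this identity back by the $C^1$ map $x\mapsto(x,v(x))$. Then \eqref{D} and \eqref{tail} bound $d\alpha_t$. This proves statement 2.

If $\xi\in\cF$, then $J$ is bounded by \eqref{J}. So \eqref{integral} shows that $J(t)=\beta(\xi)+O(\eta(t))|\xi|$ for some $\beta$. This form is closed on the leaves by statement 2, and $P_V\beta$ is invertible by \eqref{J}. This proves statement 3.

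Finally, let $f_t(x)=P_W\theta(u\nabla u)$, evaluated at $\Phi(x,t)$. By Theorem \ref{radial}, \eqref{D} and \eqref{tail}, we have $df_t=P_WP_t\alpha_t+o(1)$ on $\cF$ as $t\to\infty$. Statement 4 follows by taking $t=t_i$.
\end{proof}

By mollification, each $\alpha_t$ can be approximated uniformly, together with its differential, by smooth equivariant forms. When we use a single $\alpha_t$ below, we may therefore treat it as smooth, with the same estimates.

\section{The construction of the standard model}

We now prove the two main theorems. The leaves of $\cF$ need not be closed in $\Sigma$, so we cannot average over them. In the first subsection we average over the sphere $\Sp(W)$ instead, and this identifies the cross-section. In the second we prove a Poincar\'e lemma whose constant survives the collapse. In the third we use it to correct the coordinates at each dyadic scale. The last subsection proves Theorem \ref{main2}.

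\subsection{Identification of the cross-section}

When $l=2$, we lift $\nu$ to an angle $\varphi:\tS\to\R$, and we write $\nu$ for this lift when the target is $Y_2$.

\begin{definition}
A smooth equivariant $V$-valued 1-form $\omega$ on $\tS$ is \emph{standard} in either of the following cases.
\begin{itemize}
\item[(F)] $\omega=dy$, and $(\nu,y):\tS\to Y_l\times V$ is a diffeomorphism.
\item[(T)] $l=3$ and $\omega=dy+\omega_0e$. Here $e\in V$ is a unit vector with $A_\gamma e=\pm e$, the map $(\nu,y):\tS\to\Sp^2\times(V\cap e^\perp)$ is a principal circle bundle, and $\omega_0$ is a connection form whose curvature is a nonzero constant multiple of the area form of $\Sp^2$.
\end{itemize}
\end{definition}

A standard form defines a metric on $\Sigma\times(0,\infty)$:
$$h_\omega=|d(t\nu)+\omega|^2=dt^2+t^2|d\nu|^2+|\omega|^2.$$
In case (F) this is a standard end of flat type. In case (T), both $\tS$ and the base are simply connected. So the bundle with its connection is isomorphic to the Hopf bundle times $V\cap e^\perp$, and $h_\omega$ differs by $O(1/t)$ from a standard metric of Taub-NUT type.

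If $Q:V\to V$ is an equivariant isomorphism, then $Q\omega$ is again standard. In case (T), one sees this by splitting $Q\omega$ along $Qe$ and its orthogonal complement.

We record two facts. First, an equivariant submersion from $\tS$ to a connected Riemannian manifold on which $\Gamma$ acts isometrically is a fiber bundle. Indeed, $\Sigma$ is compact, so paths have horizontal lifts of controlled length. Second, the leaves of $\cF$ are complete, so:
\begin{itemize}
\item[$(**)$] A primitive of $P_V\beta$ maps the universal cover of a leaf onto $V$ by a bi-Lipschitz diffeomorphism. In particular, the periods of $P_V\beta$ embed the fundamental group of the leaf in $V$.
\end{itemize}

\begin{theorem}\label{standard}
There is a standard form on $\tS$.
\end{theorem}

\begin{proof}
($l\le2$) The norm $|\cdot|_t$ stretches at most one direction. So $d\alpha_t=O(\eta(t))$ in the fixed metric of $\Sigma$. Hodge theory and the $W^{1,p}$ estimate on $\Sigma$ give an equivariant form $\zeta=O(\eta(t))$ with $d\zeta=d\alpha_t$. For large $t$, the form $\omega=P_V(\alpha_t-\zeta)$ is closed and invertible on $\cF$. Write $\omega=dy$. Then $(\nu,y)$ is a local diffeomorphism, equivariant for an isometric action on $Y_l\times V$. So it is a covering, and hence a diffeomorphism.

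($l\ge3$) The map $\nu$ is a fiber bundle with connected fibers, and $\pi_2(\Sp^{l-1})$ surjects onto their fundamental group. By $(**)$, either the fibers are simply connected, or $l=3$ and their fundamental group is $\mathbb Z$. In the first case put $V'=V$.

In the second case, let $\lambda\neq0$ be the period of $P_V\beta$ over a generator, chosen continuously over $\Sp^2$. A cylinder swept out by loops in the fibers has area $O(t)$ for $|\cdot|_t$. So the integral of $d\alpha_t$ over it tends to $0$. Hence $\lambda$ is the same for all fibers, and $A_\gamma\lambda=\pm\lambda$. Put $e=\lambda/|\lambda|$ and $V'=V\cap e^\perp$.

In both cases, $P_{V'}\beta$ is exact on each fiber. Using local sections of $\nu$ and a partition of unity on the sphere, we find a continuous $y_0:\tS\to V'$ whose differential along the fibers is $P_{V'}\beta$. Then
\begin{equation}\label{cocycle}
y_0(\gamma x)=A_\gamma y_0(x)+c_\gamma(\nu(x))
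\end{equation}
for continuous functions $c_\gamma$ on the sphere. We shall make these constant.

Fix a large $t$ and let $\vartheta=P_V\alpha_t$. Its kernel is an invariant complement to $\cF$. Every $Z\in\ker\vartheta$ satisfies $|Z|_t\le Ct|d\nu(Z)|$, with $C$ independent of $t$. Indeed, this holds for the component of $Z$ orthogonal to $\cF$, and $\vartheta(Z)=0$ then bounds the other component.

For $w\ne-\nu(x)$, lift the minimal arc from $\nu(x)$ to $w$ to a curve that starts at $x$ and is tangent to $\ker\vartheta$. Call its endpoint $\tau_w(x)$. Let $Z$ be the velocity of the lift, with $|d\nu(Z)|=1$. If $\xi\in\cF$ is carried along by this transport, then
$$|Z(\vartheta(\xi))|=|d\vartheta(Z,\xi)|\le C\eta(t)|\vartheta(\xi)|.$$
The arc has length at most $\pi$. So $\tau_w^*P_V\beta=P_V\beta+O(\eta(t))$ on the fibers. Now define
$$y(x)=\int_{\Sp(W)}y_0(\tau_w(x))\,dw,$$
where $dw$ is the round probability measure. By dominated convergence, $y$ and its differential along the fibers are continuous. That differential is $P_{V'}\beta+O(\eta(t))$, so it is surjective if $t$ is large. Since $\tau_{A_\gamma w}(\gamma x)=\gamma\tau_w(x)$, equation \eqref{cocycle} gives
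$$y(\gamma x)=A_\gamma y(x)+\int_{\Sp(W)}c_\gamma(w)\,dw.$$
Thus $y$ is equivariant for an affine isometric action of $\Gamma$ on $V'$. By convolution in foliation charts and a partition of unity on $\Sigma$, we make $y$ smooth while keeping the equivariance and the surjectivity. Then
$$(\nu,y):\tS\to\Sp^{l-1}\times V'$$
is a fiber bundle with connected fibers. If $V'=V$ it is a diffeomorphism, and $\omega=dy$ is of type (F).

Otherwise the fibers of $(\nu,y)$ are circles, because the fibers of $\nu$ have fundamental group $\mathbb Z$. Orient them so that the period of $P_V\beta$ is $\lambda$. Parametrize them by $\R/|\lambda|\mathbb Z$, proportionally to arclength. This gives a principal bundle, and $\gamma$ preserves or reverses the circle action according to the sign in $A_\gamma e=\pm e$. Averaging the orthogonal connection over the circle gives a connection form $\omega_0$ such that $\omega_0e$ is equivariant.

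The group $\Gamma$ acts properly, cocompactly and isometrically on $\Sp^2\times V'$. By Hodge theory on the quotient orbifold, we may change $\omega_0$ so that its curvature is harmonic. The curvature operator of $\Sp^2\times V'$ is nonnegative, so the Bochner formula shows that this form is parallel:
$$d\omega_0=c\cdot\mathrm{area}_{\Sp^2}+\Omega,$$
where $\Omega$ is a constant 2-form on $V'$. We have $c\ne0$ since $\tS$ is simply connected.

On one fiber of $\nu$, average the closed form $\langle\beta,e\rangle$ over the circle action. The result is a bounded closed connection form. Subtracting it from $\omega_0$, we get a bounded primitive of $\Omega$ on $V'$. Stokes' theorem on large discs gives $\Omega=0$. So $\omega=dy+\omega_0e$ is of type (T).
\end{proof}

\subsection{A Poincar\'e lemma uniform in the scale}

Fix a standard form $\omega$, and consider the metrics
$$h_t=|d\nu|^2+t^{-2}|\omega|^2,\qquad t\ge1,$$
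on $\Sigma$. The norm of $t^2h_t$ is uniformly equivalent to $|\cdot|_t$. The metrics $h_t$ decrease with $t$, and their normalized volume measure does not depend on $t$. Their curvature and its derivatives are uniformly bounded.

For $v\in V$, let $\xi_v$ be the section of $\cF$ over $\tS$ with $\omega(\xi_v)=v$. These fields commute and preserve $\nu$ and $\omega$. For $l=2$, let $\partial_\varphi$ be the field with $d\varphi(\partial_\varphi)=1$ and $\omega(\partial_\varphi)=0$. In case (F), $h_t$ is locally a product and all these fields are parallel. In case (T), $h_t$ is locally a Berger sphere with fibers of length $O(1/t)$, times a flat factor. So in both cases
\begin{equation}\label{berger}
|\nabla(t\xi_v)|_{h_t}\le C|v|/t,\qquad\mathrm{Ric}(h_t)\ge\max\{l-2,0\}|d\nu|^2-Ct^{-2}h_t.
\end{equation}

Let $\zeta$ be an equivariant $\R^n$-valued 1-form. Then $v\mapsto\zeta(\xi_v)$ is a section of the flat bundle with fiber $\mathrm{Hom}(V,\R^n)$. Let $Q(\zeta)$ be its $L^2$ projection onto the parallel sections. This is a constant equivariant linear map, and it depends only on $\zeta|_\cF$. For $l=2$, let $q(\zeta)$ be the analogous projection of $\zeta(\partial_\varphi)$. Put
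$$\Pi\zeta=Q(\zeta)\omega+q(\zeta)\,d\varphi,$$
omitting the second term if $l\ne2$. Then $\Pi^2=\Pi$. Since the fields are divergence free, integration by parts on $\Sigma$ gives $\Pi(dX)=0$ for every equivariant $C^1$ function $X$.

\begin{lemma}\label{poincare}
There is a constant $C$ such that, for all large $t$ and all smooth $\zeta$ with $\Pi\zeta=0$, there is a smooth equivariant $X:\tS\to\R^n$ with
$$\sup|\zeta-dX|_t\le Ct\sup|d\zeta|_t.$$
\end{lemma}

\begin{proof}
All norms in the proof are those of $h_t$, and $\|\cdot\|$ is the normalized $L^2$ norm. After subtracting some $dX$, we may assume that $d^*\zeta=0$. We must show that $\sup|\zeta|\le C\sup|d\zeta|$. Split $\zeta=\zeta_1+\zeta_2$ into its parts along $\cF$ and along $\ker\omega$. The Bochner formula and \eqref{berger} give
$$\|\nabla\zeta\|^2+\max\{l-2,0\}\|\zeta_2\|^2\le\|d\zeta\|^2+Ct^{-2}\|\zeta\|^2.$$

Let $s$ be a section of a fixed flat orthogonal bundle over $\Sigma$, orthogonal to the parallel sections. Then $\|s\|\le C\|ds\|$ for $h_1$, since $\Sigma$ is compact. The same constant works for every $h_t$, because $h_t\le h_1$ and the normalized measure is unchanged. Apply this to the section $v\mapsto\zeta(t\xi_v)$. By \eqref{berger},
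$$\|\zeta_1\|\le C\|\nabla\zeta\|+Ct^{-1}\|\zeta\|.$$
If $l=2$, the same argument for $\zeta(\partial_\varphi)$ bounds $\|\zeta_2\|$. If $l=1$, then $\zeta_2=0$. So in all cases $\|\zeta\|\le C\|d\zeta\|$ for large $t$.

Now pull $\zeta$ back to a ball of fixed small radius in a tangent space. By Lemma \ref{mean} and volume comparison, its $L^2$ norm there is at most $C\|\zeta\|$. The interior $W^{1,p}$ estimate for $d+d^*$, with $p>n$, finishes the proof.
\end{proof}

\subsection{Coordinates at infinity}

\begin{proposition}\label{correct}
There are a standard form $\omega$ and a smooth equivariant map $X:\tS\times[T,\infty)\to\R^n$ such that
$$|X|=O(t\eta(t)),\qquad\alpha_t=dX+\omega+O(\eta(t)).$$
Here $d$ includes the $t$-derivative, and the error is measured by $\Phi^*g$.
\end{proposition}

\begin{proof}
Start with any standard form $\omega$, and put $Q=Q(\beta)$. By Theorem \ref{foliation}, $Q(\alpha_t)=Q+O(\eta)$. For $l=2$ we have $\partial_tq(\alpha_t)=O(\eta)$, so $q(\alpha_t)=O(t\eta)$ by \eqref{eta}. Since $|d\varphi|_t=O(1/t)$, in all cases
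$$|\Pi\alpha_t-Q\omega|_t=O(\eta).$$
Also $|d\Pi\alpha_t|_t=O(t^{-2})=O(\eta/t)$. Apply Lemma \ref{poincare} to $\alpha_t-\Pi\alpha_t$ at $t=2^j$. Using the bound on $\partial_t\alpha_t$, we get functions $X_j$ with
$$|\alpha_t-dX_j-Q\omega|_t=O(\eta(t)),\qquad2^{j-1}\le t\le2^{j+1}.$$
We may take each $X_j$ orthogonal to the parallel sections. In the fixed metric $h_1$ we have $d(X_{j+1}-X_j)=O(2^j\eta(2^j))$. The Poincar\'e inequality on $(\Sigma,h_1)$ gives the same bound for $\sup|X_{j+1}-X_j|$. By \eqref{eta}, it also holds for $\sup|X_j|$.

Let $X=\sum\chi_j(t)X_j$, where $\chi_j$ is a partition of unity with support in $[2^{j-1},2^{j+1}]$ and $\chi_j'=O(1/t)$. Then $X=O(t\eta)$, $\partial_tX=O(\eta)$, and
$$\alpha_t=dX+Q\omega+O(\eta).$$

It remains to show that $Q$ is an isomorphism of $V$, since then $Q\omega$ is standard. Statement 4 of Theorem \ref{foliation} and $\Pi d=0$ give $P_WQ=0$. Suppose that $Qv=0$. Integrate the last equation along an orbit of $\xi_v$ for time $t$, at level $t$. Since $\alpha_t=\beta+O(\eta)$ on $\cF$, we get $\int\beta=O(t\eta)=o(t)$. On the other hand, $\int\omega=tv$. Statement $(**)$ holds for $\omega$ as well as for $P_V\beta$, so $|\int P_V\beta|\ge c\,t|v|$ with $c>0$. Hence $v=0$.
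\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Take $\omega$ and $X$ from Proposition \ref{correct}. For large $t$, write
$$t\nu+P_WX=t'\nu',\qquad|\nu'|=1,\quad t'=t(1+O(\eta)).$$
Define $\Psi(x,t)=(x',t')$ as follows. First move $x$ along the lift to $\ker\omega$ of the short arc from $\nu$ to $\nu'$. Then apply the time one flow of $\xi_v$, with $v=P_VX(x,t)$. The map $\Psi$ is smooth and equivariant.

The first move does not change $\omega$ in case (F). In case (T), it changes $\omega$ by the integral of $d\omega$ along the arc. This is $O(\eta/t)$, because the arc has length $O(\eta)$ and $|d\nu|+|d\nu'|=O(1/t)$. The second move adds $dP_VX$. Therefore
$$\Psi^*(d(t\nu)+\omega)=d(t\nu)+dX+\omega+O(\eta/t)=d(t\nu)+\alpha_t+O(\eta).$$
So $\Psi^*h_\omega=\Phi^*g+O(\eta)$, and $\Psi$ is a local diffeomorphism for large $t$.

On the quotient by $\Gamma$, the map $\Psi$ is proper and homotopic to the inclusion. For large $T'$, the preimage of $\Sigma\times[T',\infty)$ is a covering of this set. Each component of the preimage is unbounded, and the preimage contains a connected neighborhood of infinity. So it is connected. The covering is surjective on $\pi_1$, so it has one sheet. Let $h$ be the standard metric associated with $\omega$. Since $1/t=O(\eta)$, the map $\Xi=\Psi\circ\Phi^{-1}$ is a $C^1$ diffeomorphism between neighborhoods of infinity with
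$$\Xi^*h=g+O(\eta).$$

Finally we smooth $\Xi$. Lift it to charts at $x$ and $\Xi(x)$, both rescaled by $r(x)$. In its chart, $h$ is Euclidean up to $O(1/t)$ in every $C^j$. The differential of the lift is within $O(\eta)$ of $\mathrm{O}(n)$. John's theorem \cite{John} says that such a map of a Euclidean ball is uniformly within $O(\eta)$ of a rigid motion $\mathcal A$. Fix a small $\delta$, put $s=\delta u$, and define $\Xi'(p)$ to be the solution $z$ near $\Xi(p)$ of
$$\int\chi\Big(\frac{d(p,p')^2}{s(p)^2}\Big)\exp_z^{-1}(\Xi(p'))\,d\mathrm{vol}(p')=0.$$
This center of mass is computed in the local covers, so it does not depend on the charts. As a function of $(p,z)$ in the charts, the left side is $c\,s(p)^n(\mathcal Ap-z)+O(\eta)$ in $C^2$, for a constant $c>0$. By the implicit function theorem, $\Xi'$ is smooth and $\Xi'=\mathcal A+O(\eta)$ in $C^2$. So $\Xi'^*h-g=O(\eta)$ in $C^1$ in the charts. The map $\Xi'$ is proper and homotopic to $\Xi$, so it is a diffeomorphism near infinity by the covering argument above. Its inverse is the required map $F$.

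If $g$ is Ricci-flat, the estimates for the charts hold in every $C^j$. In the definition of $s$, we then use the function from Step 2 of Theorem \ref{radial} with a fixed smoothing parameter, so that all its derivatives are bounded in the charts. The same argument gives $\Xi'=\mathcal A+O(\eta)$ in every $C^j$.
\end{proof}

\subsection{Volume growth, tangent cones and topology}

\begin{proof}[Proof of Theorem \ref{main2}]
By Theorem \ref{main1} and \eqref{eta}, we have $r\circ F=t+O(t\eta)$. The volume form of $F^*g$ is $(1+O(\eta))\,t^{l-1}dt$ times a fixed density on $\Sigma$. This proves statement 1.

The group $\Gamma$ is a discrete group of Euclidean isometries. It acts on $\R^{n-1}$ if $l\le2$, and on $\R^l\times\R^{n-l}$ or $\R^4\times\R^{n-4}$ if $l\ge3$. By Bieberbach's theorems it has a free abelian subgroup of finite index. For $l\le2$, the cross-section is a compact flat manifold, so a torus covers it. For $l\ge3$, the action on the Euclidean factor of $\tS$ is proper and cocompact. So a subgroup of finite index acts faithfully on that factor as a lattice of translations. This proves statement 3.

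Let $H$ be the closure of the image of $\Gamma$ in $\Isom(Y_l)$. Its identity component is abelian, because $\Gamma$ is virtually abelian. The fibers of $\tS\to Y_l$ are connected, and $h_t$ shrinks them. So as $t\to\infty$, the distance function of $(\Sigma,h_t)$ decreases to the pullback of the distance function of $Y_l/H$. The convergence is uniform by Dini's theorem. Rescaling $h_\omega$ by $R^{-2}$ gives the cone over $(\Sigma,h_R)$. Hence the tangent cone of $E$ is the cone over $Y_l/H$. For $l=2$, the compact space $\R/H$ is a point, an interval or a circle. This proves statement 2.
\end{proof}

\end{document}
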